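\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\SOut}{\mathrm{SOut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[theorem]{Problem}

\begin{document}

\title{The group $\Out(F_3)$ is linear}
\author{Claude}
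\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We embed $\Out(F_3)$ into the extended mapping class group of the
sphere with eight marked points, and hence into $\GL_{336}(\C)$.
This settles the last case of the linearity problem for the groups
$\Aut(F_n)$ and $\Out(F_n)$.
\end{abstract}

\section{Linear groups of automorphisms}

Let $F_n$ be the free group of rank $n$, and let
$$\Out(F_n)=\Aut(F_n)/\Inn(F_n)$$
be its group of {\em outer automorphisms}. The elements acting on the
abelianization of $F_n$ with determinant $1$ form subgroups
$\SAut(F_n)$ and $\SOut(F_n)$ of index $2$. For an oriented surface
$X$, possibly with marked points, $\Mod^\pm(X)$ denotes the group of
isotopy classes of its homeomorphisms, and $\Mod(X)$ is the
orientation preserving subgroup.

The group $\Out(F_2)$ is $\GL_2(\Z)$. In \cite{DFG}, Dyer, Formanek
and Grossman related $\Aut(F_2)$ to the braid group $B_4$, so that
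Krammer's theorem \cite{Kr1} on $B_4$ made $\Aut(F_2)$ linear. This is
why the mapping torus of an automorphism of $F_2$ is linear, in
contrast with the mapping tori of endomorphisms considered by
Dru\c{t}u and Sapir \cite{DS}. On the other hand, Formanek and Procesi
\cite{FP} proved in 1992 that $\Aut(F_n)$ is not linear for $n\ge 3$.
Since $\Aut(F_{n-1})$ embeds into $\Out(F_n)$, the group $\Out(F_n)$
is not linear for $n\ge 4$.

These results leave exactly one group, $\Out(F_3)$. Its linearity is
one of the questions in the list of Bridson and Vogtmann
\cite[Section 2.4]{BV}. We answer the question affirmatively (Theorem
\ref{main}). The reason is that $\Out(F_3)$, like $\Aut(F_2)$, is
virtually a group of braids. We map it to the mapping class group of
the surface of a cube by an explicit formula, and we prove injectivity
by lifting the map to a section of the homomorphism from the genus $3$
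handlebody group to $\Out(F_3)$ (Theorem \ref{section}).

Throughout the paper, products of maps are read from left to right,
and $[x,y]=xyx\iv y\iv$. Fix a basis $x_1,x_2,x_3$ of $F_3$, and
identify the six {\em letters} $x_i^{\pm1}$ with the standard basis
vectors of $\R^3$ and their negatives. The inverse of a letter $a$ is
denoted by $\bar a$. Thus $a\perp b$ means that $b\ne a,\bar a$, and
in that case the cross product $a\times b$ is again a letter. For
$a\perp b$, the {\em Nielsen automorphism} $E_{ab}$ takes $a$ to $ab$
and fixes the letters other than $a,\bar a$. Put
$w_{ab}=E_{ba}E_{\bar ab}E_{\bar b\bar a}$. This automorphism takes
$a$ to $\bar b$ and $b$ to $a$.

Apart from basic facts about Dehn twists and braids \cite{FM}, the
proof uses the following two results.

\begin{proposition}[Gersten, \cite{Ge}; see also \cite{Sa}]\label{gersten}
The group $\SAut(F_3)$ is generated by the $E_{ab}$, $a\perp b$, with
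defining relations
\begin{itemize}
\item[{\rm (R1)}] $E_{a\bar b}=E_{ab}\iv$;
\item[{\rm (R2)}] $[E_{ab},E_{cd}]=1$ if $a\ne c,d,\bar d$ and $b\ne c,\bar c$;
\item[{\rm (R3)}] $[E_{ab},E_{bc}]=E_{ac}$ if $a\perp c$;
\item[{\rm (R4)}] $w_{ab}=w_{\bar a\bar b}=w_{\bar ab}\iv$;
\item[{\rm (R5)}] $w_{ab}^4=1$.
\end{itemize}
\end{proposition}

\begin{proposition}[Bigelow and Budney, \cite{BB}, Section 2]\label{bb}
If $X$ is a sphere with $n\ge4$ marked points, then $\Mod(X)$ has a
faithful complex representation of dimension $n\binom{n-1}{2}$.
\end{proposition}

Proposition \ref{bb} rests on the faithfulness of the
Lawrence--Krammer representation, proved by Bigelow \cite{Big} and
Krammer \cite{Kr2}. The linearity of these mapping class groups was
obtained independently by Korkmaz \cite{Ko}.

Let $C=[-1,1]^3$. Its faces are $C_a=\{v\in C\mid v\cdot a=1\}$, one
for each letter $a$, and its edges are $C_{ab}=C_a\cap C_b$,
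$a\perp b$. The symmetry group $W$ of $C$ permutes the letters, so it
is also a subgroup of $\Aut(F_3)$. For $w\in W$ we have
$w\iv E_{ab}w=E_{w(a)w(b)}$. Let $\eps\in W$ be the reflection that
inverts $x_1$ and fixes $x_2,x_3$. Then
$\Out(F_3)=\SOut(F_3)\rtimes\la\eps\ra$.

The next lemma produces homomorphisms of $\Out(F_3)$ from twelve
elements attached to the edges of $C$.

\begin{lemma}\label{cube}
Let $t_{ab}=t_{ba}$, $a\perp b$, and $r$ be elements of a group $G$.
Suppose that
\begin{itemize}
\item[{\rm (i)}] $t_{ab}$ and $t_{cd}$ commute whenever the edges
$C_{ab}$ and $C_{cd}$ are disjoint;
\item[{\rm (ii)}] for each $a$, the product
$\delta_a=t_{ab}\,t_{a,a\times b}\,t_{a\bar b}$ is the same for all
$b\perp a$;
\item[{\rm (iii)}] $\delta_a^4=\delta_{\bar a}^4$ for each $a$;
\item[{\rm (iv)}] $r^2=1$ and $rt_{ab}r=t_{\eps(a)\eps(b)}\iv$.
\end{itemize}
Then there is a homomorphism $\Out(F_3)\to G$ that takes $\eps$ to $r$
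and $E_{ac}$ to
\begin{equation}\label{def}
e_{ac}=t_{a,c\times a}\,t_{a,a\times c}\iv .
\end{equation}
\end{lemma}

\proof The two edges in (\ref{def}) are the sides of the face $C_a$
parallel to $c$. They are disjoint, so the two factors commute. We
check the relations of Proposition \ref{gersten}. Relation (R1) is
immediate.

In (R2), either $c=\bar a$ or $c\perp a$. In the first case $e_{ab}$
and $e_{cd}$ involve edges of opposite faces. In the second case $b$
and $d$ are orthogonal to both $a$ and $c$, so all the edges involved
are parallel, and any two of them are equal or disjoint. In both cases
(i) applies.

For (R3), let $n=a\times b$, so that $c=n^k$ with $k=\pm1$. Put
$$s_1=t_{a\bar n},\qquad s_2=t_{ab},\qquad s_3=t_{an},\qquad s_4=t_{a\bar b}.$$
Since $a\times\bar n=b$, $a\times n=\bar b$ and $b\times n=a$, formula
(\ref{def}) gives
$$e_{ab}=s_1s_3\iv,\qquad e_{ac}=s_2^ks_4^{-k},\qquad
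e_{bc}=t_{\bar ab}^k\,s_2^{-k}.$$
Condition (ii), with $\bar n$ and $n$ in place of $b$, gives
$s_1s_2s_3=s_3s_4s_1$. As $s_1$ commutes with $s_3$, this says that
$e_{ab}s_2e_{ab}\iv=s_4$. The element $t_{\bar ab}$ commutes with all
the $s_i$, and $s_2$ commutes with $s_4$. Hence
$$[e_{ab},e_{bc}]=e_{ab}s_2^{-k}e_{ab}\iv s_2^k=s_4^{-k}s_2^k=e_{ac}.$$

For (R4) and (R5), let $c=a\times b$. Then
$c\times b=\bar c\times\bar b=\bar a$, and the word $w_{ab}$ is sent to
\begin{align*}
e_{ba}e_{\bar ab}e_{\bar b\bar a}
&=(t_{bc}t_{b\bar c}\iv)(t_{\bar ac}t_{\bar a\bar c}\iv)
  (t_{\bar bc}t_{\bar b\bar c}\iv)\\
&=(t_{cb}t_{c\bar a}t_{c\bar b})
  (t_{\bar c\bar b}t_{\bar c\bar a}t_{\bar cb})\iv
 =\delta_c\delta_{\bar c}\iv .
\end{align*}
Since $\bar a\times\bar b=c$ and $\bar a\times b=\bar c$, we get (R4).
The elements $\delta_c$ and $\delta_{\bar c}$ commute by (i), so (R5)
follows from (iii). Thus (\ref{def}) defines a homomorphism of
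$\SAut(F_3)$.

The inner automorphism $x\mapsto c\iv xc$ is the product of the four
commuting automorphisms $E_{ac}$, $a\perp c$. Its image is
$\prod_{a\perp c}t_{a,c\times a}t_{a,a\times c}\iv$. Each of the four
edges parallel to $c$ occurs here once with exponent $1$ and once with
exponent $-1$. So the image is trivial, and the homomorphism factors
through $\SOut(F_3)$.

Finally, $w(a)\times w(c)=\det(w)\,w(a\times c)$ for $w\in W$.
Therefore
\begin{equation}\label{equiv}
\mbox{the substitution } t_{ab}\mapsto t_{w(a)w(b)}^{\det w}
\mbox{ takes } e_{ac} \mbox{ to } e_{w(a)w(c)}.
\end{equation}
By (iv), $re_{ac}r=e_{\eps(a)\eps(c)}$. Hence the homomorphism extends
to $\SOut(F_3)\rtimes\la\eps\ra$.
\endproof

Let $\Sigma=\partial C$, with the eight vertices as marked points.

\begin{cor}\label{theta}
For one of the two orientations of $\Sigma$, the right half-twists
$t_{ab}$ about the edges $C_{ab}$ and the reflection $r=\eps$ satisfy
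the conditions of Lemma \ref{cube}. So they define a homomorphism
$\theta\colon\Out(F_3)\to\Mod^\pm(\Sigma)$.
\end{cor}

\proof Conditions (i) and (iv) are clear. The disc
$D_a=\{v\in\Sigma\mid v\cdot a\ge0\}$ contains four marked points, the
vertices of $C_a$. Its mapping class group relative to the boundary is
$B_4$. We use the standard description of the fourth root of the full
twist (see \cite{BKL}). If three consecutive sides of the square $C_a$
are listed in the correct cyclic direction, then the product of the
right half-twists about them is the braid that turns the square through
a right angle. This braid does not depend on the three sides chosen,
and its fourth power is the right Dehn twist about $\partial D_a$.

Reversing the orientation of $\Sigma$ inverts all half-twists, and so
reverses the correct direction. The cyclic directions
$C_{ab},C_{a,a\times b},C_{a\bar b}$ on the six faces are carried to
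one another by the rotations of $C$. Hence we can orient $\Sigma$ so
that all of them are correct. Then (ii) holds, already in the braid
group of $D_a$. Since $\partial D_a=\partial D_{\bar a}$, we get (iii).
\endproof

We keep this orientation from now on. Our main result is the following.

\begin{theorem}\label{main}
The homomorphism $\theta\colon\Out(F_3)\to\Mod^\pm(\Sigma)$ is
injective, and $\Out(F_3)$ is isomorphic to a subgroup of
$\GL_{336}(\C)$.
\end{theorem}

\proof The injectivity is proved in the next section (Corollary
\ref{inj}). By Proposition \ref{bb}, $\Mod(\Sigma)$ has a faithful
representation of dimension $8\binom72=168$. This subgroup has index
$2$ in $\Mod^\pm(\Sigma)$, so the induced representation of
$\Mod^\pm(\Sigma)$ is faithful and has dimension $336$.
\endproof

Together with the results quoted above, this shows that $\Aut(F_n)$ is
linear exactly for $n\le2$, and $\Out(F_n)$ is linear exactly for
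$n\le3$. The embedding also transfers to $\Out(F_3)$ several properties
that do not follow from linearity.

\begin{cor}\label{pure}
A subgroup of finite index in $\Out(F_3)$ embeds into the pure braid
group $P_7$. This subgroup is bi-orderable and residually torsion-free
nilpotent. Moreover, $\Out(F_3)$ has finite asymptotic dimension.
\end{cor}

\proof The pure mapping class group of $\Sigma$ has finite index in
$\Mod^\pm(\Sigma)$, and its direct product with $\Z$ is $P_7$
\cite[Section 9.3]{FM}. Pure braid groups are bi-orderable \cite{KR}
and residually torsion-free nilpotent \cite{FR}, and both properties
pass to subgroups. Mapping class groups have finite asymptotic dimension
\cite{BBF}. This property passes to subgroups and to finite extensions.
\endproof

The representation in Theorem \ref{main} has transcendental entries,
and we have not tried to minimize its dimension.

\begin{prob}
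Does $\Out(F_3)$ embed into $\GL_m(\Z)$ for some $m$? What is the
smallest dimension of a faithful complex representation of $\Out(F_3)$?
\end{prob}

Homomorphisms from $\Out(F_3)$ to mapping class groups with infinite
image were constructed by Bridson \cite{Br}, using free quotients of
subgroups of finite index. The same paper describes the geometry of the
abelian subgroup generated by the four automorphisms $E_{ac}$ with a
given $c$, and that description was one of the sources of formula
(\ref{def}). The other source is \cite{DFG}: on a single face,
(\ref{def}) is the familiar embedding of $F_2$ into $B_4$ as the normal
closure of $\sigma_1\sigma_3\iv$. Nothing similar is possible for
$\Aut(F_3)$ or for $\Out(F_n)$, $n\ge4$, because Brendle and
Hamidi-Tehrani \cite{BH} proved that the non-linear subgroup used in
\cite{FP} does not occur in mapping class groups.

\section{Representations in the handlebody group}

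To recover an outer automorphism from its image under $\theta$, we pass
to the double cover of $\Sigma$ branched over the vertices. This cover
bounds a handlebody, which is easiest to see inside the $3$-torus.

Write the circle $\R/4\Z$ as the union of the arcs $I=[-1,1]$ and
$J=[1,3]$, and let $T=(\R/4\Z)^3$. Let $H$ be the set of points of $T$
with at least two coordinates in $I$. This is a regular neighborhood of
the union $R$ of the three coordinate circles through $0$, so it is a
handlebody of genus $3$. It consists of the cube $C=I^3$ and three more
cubes, each joining two opposite faces of $C$. Its boundary $S$
consists of twelve squares:\footnote{The preimage of $S$ in $\R^3$ is
the skew polyhedron $\{4,6\,|\,4\}$ of Petrie and Coxeter, a polyhedral
form of the Schwarz P-surface.} on each of them one coordinate is
constant and equal to $\pm1$, another runs over $I$, and the third runs
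over $J$.

We identify $\pi_1(H,0)$ with $F_3$ by letting a letter $a$ be the loop
$s\mapsto-4sa$, $0\le s\le1$. This loop leaves $C$ through the face
$C_{\bar a}$ and returns through the face $C_a$. The group $W$ acts
linearly on $T$ and preserves $H$. Each $w\in W$ induces the
automorphism $w$ of $F_3$.

Let $f\colon\R/4\Z\to I$ be the identity on $I$ and the map
$s\mapsto2-s$ on $J$. Applying $f$ to every coordinate gives a
$W$-equivariant map $p\colon S\to\Sigma$. It maps each of the twelve
squares homeomorphically onto a face, with two squares over each face.
The involution
$$\iota(v)=(2,2,2)-v$$
preserves $S$, and its orbits on $S$ are the fibers of $p$. Its fixed
points are the eight points $(\pm1,\pm1,\pm1)$. Thus $p$ is a double
cover branched exactly over the marked points of $\Sigma$. We orient
$S$ so that $p$ preserves orientation. The preimage of the edge
$C_{ab}$ is the circle
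$$\ell_{ab}=\{v\in T\mid v\cdot a=v\cdot b=1\}.$$

\begin{lemma}\label{lift}
The right Dehn twists $t_{ab}$ about the circles $\ell_{ab}$ and the
reflection $r=\eps$ of $S$ satisfy the conditions of Lemma \ref{cube}.
So they define a homomorphism $\Theta\colon\Out(F_3)\to\Mod^\pm(S)$.
For every $g$, the class $\Theta(g)$ contains a lift of a homeomorphism
representing $\theta(g)$.
\end{lemma}

\proof Disjoint edges have disjoint preimages, which gives (i). The
reflection $\eps$ reverses the orientation of $S$ and takes $\ell_{ab}$
to $\ell_{\eps(a)\eps(b)}$, which gives (iv).

Lifting homeomorphisms from $D_a$ to $p\iv(D_a)$ defines a homomorphism
from the braid group of $D_a$ to $\Mod(S)$. It takes the half-twist
about an arc to the Dehn twist about the preimage of that arc
\cite[Section 9.4]{FM}. Since (ii) holds in the braid group, it holds
in $\Mod(S)$. As $D_a$ contains four branch points,
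$p\iv(\partial D_a)$ consists of two circles, and the full twist lifts
to the product of the right Dehn twists about them. These circles are
the same for $a$ and $\bar a$, which gives (iii).

The last statement holds for $\eps$ and for the $E_{ac}$, and these
generate $\Out(F_3)$.
\endproof

Let $\HH\le\Mod^\pm(S)$ be the (extended) {\em handlebody group},
consisting of the classes of homeomorphisms that extend to $H$. Since
$\pi_1(S)\to\pi_1(H)$ is onto, the action of an extension on $\pi_1(H)$
gives a well-defined homomorphism $\kappa\colon\HH\to\Out(F_3)$. For
handlebodies of higher genus, a theorem of Hensel says that the
corresponding homomorphism has no section, even over a subgroup of
finite index (see \cite[Section 3.B]{AHHW}). Genus $3$ turns out to be
an exception.

\begin{theorem}\label{section}
The image of $\Theta$ lies in $\HH$, and $\kappa(\Theta(g))=g$ for all
$g\in\Out(F_3)$.
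\end{theorem}

\proof Both statements hold for $g=\eps$, so it is enough to consider
$g=E_{ac}$. Put $b=c\times a$. Then
$e_{ac}=\Theta(E_{ac})=t_{ab}t_{a\bar b}\iv$.

The set $V=\{v\in T\mid v\cdot a,\ v\cdot b\in I\}$ is a solid torus in
$H$. It is the product of the square $I^2$, with coordinates
$(v\cdot a,v\cdot b)$, and the circle in the direction $c$. Let
$Y\subset V$ be the product of that circle and the broken line with
successive vertices
$$(1,-1),\qquad (\tfrac12,-\tfrac12),\qquad (\tfrac12,\tfrac12),\qquad (1,1).$$
The interior of the annulus $Y$ lies in the interior of $V$, and
$\partial Y=\ell_{a\bar b}\cup\ell_{ab}\subset S$. So $Y$ is properly
embedded in $H$. It meets $R$ transversally in the single point $a/2$.

Choose a thin product neighborhood $Y\times[0,1]$ that meets $S$ in
$\partial Y\times[0,1]$ and meets $R$ in one short arc crossing it. Let
$h$ be the twist of $H$ along $Y$: it rotates $Y\times\{s\}$ through
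the angle $2\pi s$ and is the identity elsewhere. The restriction of
$h$ to $S$ is a right Dehn twist about one component of $\partial Y$
and a left Dehn twist about the other. Hence it represents
$e_{ac}^{\pm1}$, and $e_{ac}\in\HH$.

The loops $b$ and $c$ miss the support of $h$, so $h$ fixes them. The
loop $a$ crosses $Y$ once, at the point $a/2$, on its way from the face
$C_a$ back to $0$. At that point $h$ inserts one turn around the core
of $Y$. Sliding this turn inside $V$ along the segment from $a/2$ to
$0$, we obtain the loop $c^{\pm1}$. Thus $h$ takes $a$ to $ac^{\pm1}$,
and
$$\kappa(e_{ac})=E_{ac}^{\,\eta},\qquad \eta=\pm1 .$$

It remains to determine the sign. An element $w\in W$ changes the
orientation of $S$ by $\det w$. By (\ref{equiv}), it conjugates
$e_{ac}$ to $e_{w(a)w(c)}$ in $\HH$. Also $\kappa(w)=w$ conjugates
$E_{ac}$ to $E_{w(a)w(c)}$. Since $W$ is transitive on the pairs
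$a\perp c$, the sign $\eta$ is the same for all pairs. Applying
$\Theta$ and then $\kappa$ to (R3), we get
$$[E_{ab}^{\,\eta},E_{bc}^{\,\eta}]=E_{ac}^{\,\eta}$$
in $\Out(F_3)$. In $\GL_3(\Z)$ the image of $E_{ac}=[E_{ab},E_{bc}]$
commutes with the images of $E_{ab}$ and $E_{bc}$. So there the left
side equals $E_{ac}^{\,\eta^2}=E_{ac}$. As this matrix has infinite
order, $\eta=1$.
\endproof

The following statement completes the proof of Theorem \ref{main}.

\begin{cor}\label{inj}
The homomorphisms $\Theta$ and $\theta$ are injective.
\end{cor}

\proof For $\Theta$ this follows from Theorem \ref{section}. Suppose
that $\theta(g)=1$. By Lemma \ref{lift}, $\Theta(g)$ contains a lift of
a homeomorphism of $\Sigma$ that is isotopic to the identity relative
to the marked points. Lifting the isotopy, we see that $\Theta(g)$ is
trivial or is the class of $\iota$.

Assume that it is the class of $\iota$. This involution preserves the
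orientation of $S$, while $\Theta$ takes every element outside
$\SOut(F_3)$ to an orientation reversing class. So $g\in\SOut(F_3)$. On
the other hand, $\iota$ acts as $-1$ on $H_1(S;\Q)$, because
$S/\iota$ is a sphere. Then $g=\kappa(\Theta(g))$ acts as $-1$ on the
quotient $H_1(H;\Q)=\Q^3$, with determinant $-1$. This is a
contradiction. Hence $\Theta(g)=1$ and $g=1$.
\endproof

The first homology of $S$ already sees more of $\Out(F_3)$ than the
abelianization of $F_3$ does. The example below is not used in the
proofs above.

\begin{example}
The $6$-dimensional representation of $\Out(F_3)$ on $H_1(S;\Q)$ does
not factor through $\GL_3(\Z)$.
\end{example}

Let $a,b,c$ be pairwise orthogonal letters, let $\la\,,\ra$ be the
intersection form, and let $d\ne0$ be the class of the meridian
$\partial C_a$. The circles over the four sides of $C_a$, suitably
oriented, have classes $\alpha,\alpha+d,\beta,\beta+d$, where
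$\la\alpha,\beta\ra=\pm1$ and $\la\alpha,d\ra=\la\beta,d\ra=0$. So, up
to inversion, $e_{ab}$ and $e_{ac}$ act as $1+N_\alpha$ and
$1+N_\beta$, where
$$N_\gamma(x)=\la x,\gamma\ra d+\la x,d\ra(\gamma+d).$$
We have $N_\alpha(N_\beta(x))=\la x,d\ra\la\beta,\alpha\ra d
=-N_\beta(N_\alpha(x))$. Hence these operators do not commute, although
$E_{ab}$ and $E_{ac}$ commute in $\GL_3(\Z)$.

As we understand it, the statement of the theorem of Kielak \cite{Ki}
on small representations of $\Out(F_3)$ excludes such an example in
dimension $6$. So we point out that one can also be obtained with no
topology. The Mal'cev Lie algebra of the free nilpotent quotient of
$F_3$ of class $2$ is $L=L_1\oplus L_2$, where $L_1=\Q^3$ and
$L_2=\Lambda^2L_1$. The group $\Aut(F_3)$ maps to
$\Aut(L)=\Hom(L_1,L_2)\rtimes\GL(L_1)$. The inner derivations form a
submodule of $\Hom(L_1,L_2)$ with an invariant complement $U$, and
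projecting the first coordinate to $U$ is an endomorphism of $\Aut(L)$.
The resulting action of $\Aut(F_3)$ on the $6$-dimensional space $L$ is
trivial on $\Inn(F_3)$ and non-trivial on the automorphism
$x_1\mapsto x_1[x_2,x_3]$.

Finally, the closure of $T\setminus H$ is the handlebody $\iota(H)$,
and the image of $\Theta$ commutes with $\iota$. So every class in this
image extends over both sides of the Heegaard surface $S$ of the
$3$-torus. The automorphisms of this Heegaard splitting were studied by
Johnson \cite{Jo}, who found a finite generating set. His generators
include handle slides that closely resemble our $e_{ac}$, and this
suggests a positive answer to the following question.

\begin{prob}
Is $\Theta(\Out(F_3))$ the whole group of mapping classes of $S$ that
extend over both $H$ and $\iota(H)$?
\end{prob}

\begin{thebibliography}{AHHW}

\bibitem[AHHW]{AHHW} N. Andrew, S. Hensel, S. Hughes, R. D. Wade.
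Problems on handlebody groups, arXiv:2502.21177.

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg, K. Fujiwara. Constructing
group actions on quasi-trees and applications to mapping class groups.
Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015), 1--64.

\bibitem[Big]{Big} S. Bigelow. Braid groups are linear. J. Amer. Math.
Soc. 14 (2001), 471--486.

\bibitem[BB]{BB} S. Bigelow, R. Budney. The mapping class group of a
genus two surface is linear. Algebr. Geom. Topol. 1 (2001), 699--708.

\bibitem[BKL]{BKL} J. Birman, K. H. Ko, S. J. Lee. A new approach to
the word and conjugacy problems in the braid groups. Adv. Math. 139
(1998), 322--353.

\bibitem[BH]{BH} T. Brendle, H. Hamidi-Tehrani. On the linearity
problem for mapping class groups. Algebr. Geom. Topol. 1 (2001),
445--468.

\bibitem[Br]{Br} M. R. Bridson. The rhombic dodecahedron and semisimple
actions of $\Aut(F_n)$ on CAT(0) spaces. Fund. Math. 214 (2011),
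13--25.

\bibitem[BV]{BV} M. R. Bridson, K. Vogtmann. Automorphism groups of
free groups, surface groups and free abelian groups. In: Problems on
mapping class groups and related topics, Proc. Sympos. Pure Math. 74,
Amer. Math. Soc., 2006, 301--316.

\bibitem[DS]{DS} C. Dru\c{t}u, M. Sapir. Non-linear residually finite
groups. J. Algebra 284 (2005), 174--178.

\bibitem[DFG]{DFG} J. L. Dyer, E. Formanek, E. K. Grossman. On the
linearity of automorphism groups of free groups. Arch. Math. (Basel) 38
(1982), 404--409.

\bibitem[FR]{FR} M. Falk, R. Randell. Pure braid groups and products of
free groups. In: Braids, Contemp. Math. 78, Amer. Math. Soc., 1988,
217--228.

\bibitem[FM]{FM} B. Farb, D. Margalit. A primer on mapping class
groups. Princeton University Press, 2012.

\bibitem[FP]{FP} E. Formanek, C. Procesi. The automorphism group of a
free group is not linear. J. Algebra 149 (1992), 494--499.

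\bibitem[Ge]{Ge} S. M. Gersten. A presentation for the special
automorphism group of a free group. J. Pure Appl. Algebra 33 (1984),
269--279.

\bibitem[Jo]{Jo} J. Johnson. Automorphisms of the three-torus
preserving a genus three Heegaard splitting, arXiv:0708.2683.

\bibitem[Ki]{Ki} D. Kielak. Low-dimensional free and linear
representations of $\Out(F_3)$. J. Group Theory 16 (2013), 913--949.

\bibitem[KR]{KR} D. M. Kim, D. Rolfsen. An ordering for groups of pure
braids and fibre-type hyperplane arrangements. Canad. J. Math. 55
(2003), 822--838.

\bibitem[Ko]{Ko} M. Korkmaz. On the linearity of certain mapping class
groups. Turkish J. Math. 24 (2000), 367--371.

\bibitem[Kr1]{Kr1} D. Krammer. The braid group $B_4$ is linear. Invent.
Math. 142 (2000), 451--486.

\bibitem[Kr2]{Kr2} D. Krammer. Braid groups are linear. Ann. of Math.
(2) 155 (2002), 131--156.

\bibitem[Sa]{Sa} T. Satoh. Twisted second homology groups of the
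automorphism group of a free group, arXiv:math/0608374.

\end{thebibliography}
\end{document}
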